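\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\UU}{\operatorname{U}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\GL}{\operatorname{GL}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\bd}{\partial}
\newcommand{\x}{\times}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CP}{{\mathbb C \mathbb P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fz}{{\mathfrak z}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\G}{\Gamma}
\newcommand{\Sg}{\Sigma}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
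\newtheorem{remark}[theorem]{Remark}

\title{Symplectic resolution of orbifolds with arbitrary isotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every symplectic orbifold has a symplectic resolution, with no assumption on the
dimension, the isotropy or the compactness. For compact orbifolds the resolution is equivariant, its
local models can be prescribed, and they determine it up to deformation. In particular, compact
symplectic Calabi--Yau $6$-orbifolds have crepant symplectic resolutions, as conjectured by Fine and Panov.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Near each of its points, a symplectic orbifold looks like a quotient $\CC^n/\G$ by a finite unitary
group. These quotients are algebraic varieties, so each one can be resolved. The resolution problem
asks for a global version: a symplectic manifold which differs from the orbifold only in a small
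neighbourhood of the points with non-trivial isotropy. It goes back to Gromov \cite{G}.

Isolated singularities were resolved by McCarthy and Wolfson \cite{MW} in dimension $4$, and by
Cavalcanti, Fern\'andez and Mu\~noz \cite{CFM} in every dimension. Niederkr\"uger and Pasquotto
\cite{NP1,NP2} used symplectic cuts to treat the orbifolds obtained by reduction of Hamiltonian torus
actions. Mu\~noz and Rojo \cite{MR} resolved the orbifolds whose isotropy set is a disjoint union of compact
submanifolds, each with constant isotropy group, by applying an equivariant algebraic resolution to
the fibers of the normal bundles. All compact $4$-orbifolds were resolved by Chen \cite{C} and, by
another method, by Mart\'in-Merch\'an and Rojo \cite{MMR}. The general case is recorded as an open problem in
\cite{C}.

In higher dimensions, some particular orbifolds with intersecting strata have also been resolved.
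These include the symmetric products of symplectic $4$-manifolds (Voisin \cite{Vo}) and the Calabi--Yau
$6$-orbifolds studied by Fine and Panov \cite{FP}. Abouzaid and Bai \cite{AB} resolve all compact normally
complex orbifolds by smooth manifolds. Their construction is aimed at bordism and does not
provide symplectic forms.

In this paper we solve the problem in general. Instead of treating one stratum at a time, we
resolve all of them at once, in three steps.

First we construct symplectic tubular neighbourhoods of
the strata which are linear with respect to each other. They are a symplectic counterpart of the
straightenings of Bai and Xu \cite{BX}. In the resulting charts the functorial algebraic resolutions
glue, as they do in \cite{MR} along a single stratum, and give an almost complex manifold $\tilde X$.

The second step deals with the main difficulty, which is that the pull-back of $\om$ to $\tilde X$ is not smooth. In our
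charts its singular part is $dd^c$ of a continuous function. We approximate this function by smooth functions of
the invariant polynomials, and patch the approximations with a regularized maximum. The method is the one
introduced by Richberg \cite{R} and used by Varouchas \cite{Va} on K\"ahler spaces; the regularized
maximum is known to work on almost complex manifolds \cite{P,Su}. The outcome is a smooth closed
semipositive form, degenerate only in the directions contracted by the resolution.

In the third step we
add a small multiple of a curvature form which is positive in those directions. The last two steps
need the isotropy set to be compact. Around its non-compact components we use Gromov's $h$-principle.

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(X,\om)$ be a symplectic orbifold and let $U$ be an open neighbourhood of its isotropy set $\Sg$.
There are a symplectic manifold $(\tilde X,\tilde\om)$ and a proper surjective map $b:\tilde X\to X$ such that:
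\begin{enumerate}
\item Locally over $X$, the map $b$ is the product of the identity of $\RR^{2d}$ and a projective
resolution of a quotient $\CC^k/\G$. It is a diffeomorphism over $X-\Sg$.
\item $\tilde\om=b^*\om$ outside $b^{-1}(U)$.
\end{enumerate}
\end{theorem}

The map $b$ has the same local form as the one in \cite{MR}. In particular it is smooth when $\CC^k/\G$ is
embedded in an affine space by invariant polynomials.

For compact $\Sg$ we prove more. A \emph{polarized resolution system} is a choice of resolutions of the
local quotients, and of relatively ample divisors on them, which is compatible with linear symmetries and
with passing to nearby points (Definition \ref{def:system}). Such a system exists whenever $\Sg$ is compact.

\begin{theorem}\label{thm:compact}
Suppose that $\Sg$ is compact, and fix a polarized resolution system for the local models of $X$. Then
Theorem \ref{thm:main} holds with the local resolutions of this system. Moreover:
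\begin{enumerate}
\item There are almost complex structures $J$ on $X$ and $\tilde J$ on $\tilde X$, tamed by $\om$ and
$\tilde\om$, which correspond under $b$ over $X-\Sg$.
\item If a compact Lie group $G$ acts on $(X,\om)$, the resolution can be chosen so that the action lifts
to $(\tilde X,\tilde\om)$. If the action is Hamiltonian then so is the lifted one, with the same moment map
outside $b^{-1}(U)$.
\item If $X$ is compact then, up to diffeomorphism and deformation of the symplectic form,
$(\tilde X,\tilde\om)$ does not depend on $U$ or on the other choices in the construction.
\end{enumerate}
\end{theorem}

The freedom to choose the local resolutions has the following consequence.

\begin{corollary}\label{cor:CY}
Let $(X,\om)$ be a compact symplectic $6$-orbifold whose isotropy groups lie in $\SU(3)$. Then $X$ has a
symplectic resolution which is crepant, that is, $K_{\tilde X}\cong b^*K_X$. In particular, if the canonical
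orbifold line bundle of a compact symplectic $6$-orbifold is trivial, then the orbifold has a symplectic resolution
with $c_1(\tilde X)=0$ in $H^2(\tilde X,\ZZ)$.
\end{corollary}

This proves Conjecture 21 of Fine and Panov \cite{FP}. The corollary is deduced in the last section,
together with some other applications.

\section{Symplectic orbifolds and their local models}\label{sec:models}

We use the conventions of \cite[Sections 2 and 3]{MR}. Thus orbifolds are effective, Hausdorff, second countable and
without boundary. Orbifold functions and tensors are those which are smooth and invariant in every chart.
A smooth action of a Lie group $G$ on $X$ is one for which $(g,p)\mapsto(g,gp)$ is an orbifold
diffeomorphism of $G\x X$.

Let $(X,\om)$ have dimension $2n$. Let $X_d$ be the set of points whose isotropy group has a fixed
subspace of dimension $2d$ in the tangent space. In a linear chart around $p\in X_d$, with group the
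isotropy group $\G$ of $p$, the stabilizer of a point not fixed by $\G$ has a strictly larger fixed subspace.
Hence $X_d$ is a symplectic manifold, given in this chart by the fixed subspace of $\G$, and
$X_{<d}=X_0\cup\dots\cup X_{d-1}$ is closed. The isotropy set is $\Sg=X_{<n}$.

\begin{definition}
A \emph{model} is a pair $(N,\G)$, where $N$ is a hermitian vector space and $\G<\UU(N)$ is a finite
group with $N^\G=0$. An isomorphism of models is a unitary map which conjugates one group to the other.

If $v\in N$ has stabilizer $H$, we write $N=N^H\oplus N_H$ with $N_H=(N^H)^\perp$, and call the model
$(N_H,H)$ the \emph{slice} at $v$.
\end{definition}

The model of $X$ at $p\in X_d$ is the symplectic normal space to $X_d$, with an invariant compatible
complex structure. These complex structures form a connected set, so the model is well defined up to
isomorphism. The models at nearby points are its slices. Thus only finitely many models occur if $\Sg$ is compact.

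We fix some notation for a model $(N,\G)$. The open ball of radius $r$ is $N_r$. The centralizer of $\G$ in
$\GL(N)$ is $Z$, and $\fz$ is the Lie algebra of $Z_u=Z\cap\UU(N)$. The group $Z$ preserves all the
splittings $N^H\oplus N_H$. Let $W$ be the dual of the space of $\G$-invariant polynomials of degree at most $|\G|$, and let
$$
\iota:N\to W
$$
be the evaluation map. It is $Z$-equivariant. These polynomials generate the ring of invariants, so
$\iota$ induces a closed embedding of $N/\G$, which we also call $\iota$. We fix a $Z_u$-invariant hermitian
norm on $W$.

Given an almost complex structure $J$, we put
$$
d^cf=-\tfrac14\, df\circ J,\qquad \sigma[\zeta]=\sigma(\zeta,J\zeta),
$$
for a function $f$ and a $2$-form $\sigma$. So $\sigma$ tames $J$ if $\sigma[\zeta]>0$ for all $\zeta\neq0$.
The standard form of $N$ is $\om_N=dd^c|v|^2$.

Let $(B,J_B)$ be an almost complex manifold and $A\in\Omega^1(B,\fz)$. Let $Y$ be a complex manifold with a
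holomorphic action of $Z$, and denote by $a_Y$ the vector field generated by $a\in\fz$. For a tangent vector
$\zeta=(\xi,w)$ to $B\x Y$, define its vertical part by
$$
\zeta^{\mathrm v}=w+A(\xi)_Y .
$$
Let $J_A$ be the almost complex structure on $B\x Y$ for which $\zeta\mapsto(\xi,\zeta^{\mathrm v})$ is
complex linear. An equivariant holomorphic map $Y\to Y'$ induces a pseudoholomorphic map $B\x Y\to B\x Y'$.

\begin{lemma}\label{lem:coupling}
Let $f$ be a smooth $Z_u$-invariant function on $N_r$, regarded as a function on $(B\x N_r,J_A)$. Let
$F_A=dA+A\wedge A$. Then at a point $(x,v)$,
\begin{align*}
d^cf(\zeta)&=d^c_Nf(\zeta^{\mathrm v}),\\
dd^cf(\zeta_1,\zeta_2)&=dd^c_Nf(\zeta_1^{\mathrm v},\zeta_2^{\mathrm v})+d^c_Nf\big(F_A(\xi_1,\xi_2)v\big),
\end{align*}
where $d^c_N$ is the operator of $N$.
\end{lemma}

\begin{proof}
By invariance $df(\zeta)=df(\zeta^{\mathrm v})$, which gives the first formula. Both sides of the second are
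unchanged by gauge transformations $(x,v)\mapsto(x,z(x)v)$ with $z:B\to Z_u$, so we may assume that $A$
vanishes at $x$. Write $A=\sum A^ja_j$ in a basis of $\fz$. Then $d^cf=d_N^cf+\sum d^c_Nf(a_jv)A^j$, and the
second formula follows by differentiating.
\end{proof}

For a symplectic form $\om_B$ on $B$ we consider on $B\x N$ the closed form
\begin{equation}\label{eqn:omA}
\om_A=\om_B+dd^c|v|^2 .
\end{equation}
This is Sternberg's minimal coupling form \cite{St}. By Lemma \ref{lem:coupling}, it equals $\om_B\oplus\om_N$ along
$B\x\{0\}$, and the $\om_A$-orthogonal of a fiber $\{x\}\x N$ is the horizontal space $\{\zeta^{\mathrm v}=0\}$.

\section{Compatible tubular neighbourhoods of the strata}\label{sec:tubular}

Let $J$ be an orbifold almost complex structure tamed by $\om$ on an open set $O\subset X$. A \emph{standard
chart} is an orbifold chart $\phi:B\x N_r\to O$ in which $(\om,J)=(\om_A,J_A)$ for some $\om_B$, $J_B$ and $A$.
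Here $B\subset\RR^{2d}$ is open, $(N,\G)$ is a model, and the group of the chart is $\G$, acting on the
second factor. The chart is \emph{centred} at the points of $\phi(B\x\{0\})$.

The basic observation is that a standard chart can be \emph{recentred} at any point $(x_0,v_0)$. Let $H$ be
the stabilizer of $v_0$, and write $v=v'+v''\in N^H\oplus N_H$. Let $B'$ be a small neighbourhood of $(x_0,v_0)$ in
$B\x N^H$. Since $A$ preserves the splitting,
$$
\om_A=\big(\om_B+dd^c|v'|^2\big)+dd^c|v''|^2 ,
$$
where the first term is a form on $B'$. Also $J_A$ is the structure associated with its own restriction to $B'$
and with the pull-back of $A|_{N_H}$ to $B'$. So $B'\x(N_H)_{r'}$ is a standard chart for small $r'$.

\begin{definition}\label{def:normal}
A \emph{normal structure} on $O$ consists of an almost complex structure $J$ tamed by $\om$, and a family of
standard charts covering $O$, with the following property. If two charts are recentred at the same point of $O$,
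the germ of the change of charts has the form
\begin{equation}\label{eqn:change}
(x,v)\mapsto(f(x),u(x)v),\qquad u(x)\ \text{unitary}.
\end{equation}
Two normal structures \emph{agree} on an open set if they have the same $J$ there, and their charts together form
a normal structure there.
\end{definition}

A change of charts intertwines the two groups through a fixed isomorphism. So in \eqref{eqn:change}
\begin{equation}\label{eqn:z}
u(x)=u_0\,z(x),\qquad z(x)\in Z_u,
\end{equation}
where $u_0$ is an isomorphism of models. In particular, \eqref{eqn:change} keeps its form when both charts are
recentred at a nearby point. We always include in the family the restrictions and recentrings of its charts.

\begin{proposition}\label{prop:normal}
Every symplectic orbifold has a normal structure. More precisely, a normal structure defined near a closed set
$\Lambda\subset X$ agrees near $\Lambda$ with a normal structure on $X$.
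\end{proposition}

\begin{proof}
Put $\Lambda_d=\Lambda\cup X_{<d}$, so that $\Lambda_0=\Lambda$ and $\Lambda_{n+1}=X$. Suppose that we have a
normal structure on an open set $O\supset\Lambda_d$. It suffices to find one on a neighbourhood of
$\Lambda_{d+1}$ which agrees with it near $\Lambda_d$. Choose an open set $O'\supset\Lambda_d$ with
$\overline{O'}\subset O$, and put
$$
S=X_d,\qquad L=S\cap\overline{O'} .
$$
Both are closed in $X-X_{<d}$. Let $\nu\to S$ be the normal orbifold bundle. In a chart, its fiber is the unique
invariant complement of $T_xS$. It is therefore orthogonal to $T_xS$ for $\om$ and for every orbifold metric.

Consider triples $(J_S,j,\nabla)$, where $J_S$ is an almost complex structure on $S$ tamed by $\om|_S$, $j$ is an
$\om$-compatible complex structure on $\nu$, and $\nabla$ is a unitary connection on $\nu$. The last two are
required to be invariant under the local groups. In an equivariant unitary trivialization $\nabla=d+A$, with
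$A$ taking values in $\fz$. So a triple defines $(\om_\nu,J_\nu)$ on the total space of $\nu$, given locally by
$(\om_A,J_A)$. Near the zero section $\om_\nu$ tames $J_\nu$, and there the trivializations form a normal structure.

\smallskip\noindent\emph{Step 1: the data over $S\cap O$.}
A standard chart centred at a point of $S\cap O$ is also a trivialization of $\nu$. By \eqref{eqn:change}, the
maps which are the identity in these coordinates patch to an open embedding $\vartheta$ into $X$ of a neighbourhood of
$S\cap O$ in $\nu$. The hermitian structures patch for the same reason. The connections patch because their
horizontal spaces are the $\vartheta^*\om$-orthogonals of the fibers. With $J_S=J|_{TS}$, we get a triple over
$S\cap O$, and $\vartheta$ identifies its normal structure with the given one near $S\cap O$.

\smallskip\noindent\emph{Step 2: extension of the triple.}
Take a compatible orbifold almost complex structure $J_0$ on $X$. It preserves $TS$ and $\nu$. The Cayley
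transform $I\mapsto(I+J_0)^{-1}(I-J_0)$ identifies the tame complex structures on a symplectic vector space, and
also the compatible ones, with a convex set containing $0$ \cite[Section 1.1]{Au}. We multiply the transforms of $J_S$ and $j$
by a function on $S$ which is supported in $S\cap O$ and equals $1$ near $L$. Then we extend the connection with a
partition of unity. This gives a triple on $S$ which is the previous one near $L$.

\smallskip\noindent\emph{Step 3: extension of the embedding.}
Give $\nu$ the metric which is the orthogonal sum of the fiber metric and the horizontal lift of a metric on $S$.
The gradient of $|v|$ is the unit radial vector field, so the rays $t\mapsto tv$ are geodesics. Choose an
orbifold metric on $X-X_{<d}$ which corresponds to this one under $\vartheta$ near $L$. Its normal exponential map
$\exp$ is an orbifold diffeomorphism between neighbourhoods of $S$ in $\nu$ and in $X$, and equals $\vartheta$
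near $L$.

The closed form $\exp^*\om-\om_\nu$ vanishes at the points of $S$ and on a neighbourhood of $L$ in $\nu$. The
radial homotopy operator gives a primitive $\gamma$ with the same two properties. The forms
$\om_t=\om_\nu+t\,d\gamma$, $0\le t\le1$, are symplectic near $S$. The orbifold vector field $Y_t$ defined by
$\om_t(Y_t,\cdot)=-\gamma$ vanishes on $S$ and near $L$, so its flow exists up to time $1$ on a neighbourhood of $S$.
Composing $\exp$ with the time $1$ map, we get by Moser's argument a symplectomorphism from a neighbourhood of $S$ in
$(\nu,\om_\nu)$ to a neighbourhood $T$ of $S$ in $X$, equal to $\vartheta$ near $L$. After shrinking $T$, it carries
the normal structure of $\nu$ to a normal structure on $T$.

\smallskip\noindent\emph{Step 4: gluing.}
The structures on $T$ and $O$ agree on an open neighbourhood $V$ of $L$. The set $T'=T-(\overline{O'}-V)$ is open,
contains $S$, and satisfies $T'\cap O'\subset V$. So they define a normal structure on
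$O'\cup T'\supset\Lambda_{d+1}$.
\end{proof}

Parts (2) and (3) of Theorem \ref{thm:compact} need two variants. A normal structure is \emph{invariant} under a
group $G$ if $J$ is invariant and the action has the form $(g,x,v)\mapsto(f(g,x),u(g,x)v)$, with $u$ unitary, near
every point $(g_0,x_0,0)$, in charts centred at a point and at its image. A \emph{smooth family} of normal
structures is defined as in Definition \ref{def:normal}, on an open subset of $[0,1]\x X$, with $J$, the
charts, $f$ and $u$ depending smoothly on $t\in[0,1]$, and with germs taken in all the variables.

\begin{proposition}\label{prop:variants}
If a compact Lie group acts on $(X,\om)$, there is an invariant normal structure. Any two normal structures on
$(X,\om)$ are joined by a smooth family.
\end{proposition}

\begin{proof}
For the first statement we run the previous induction with $\Lambda=\emptyset$. The sets $X_d$ are invariant, and
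every neighbourhood of an invariant set contains an invariant neighbourhood. If the structure on $O$ is invariant,
then so is the triple of Step 1, and by compactness of the group $\vartheta$ is equivariant near $S\cap O$. We
average the cut-off function, the connection and the metrics, and take $J_0$ associated with an invariant metric.
Then $\exp$, $\gamma$ and the flow are equivariant. The group acts on $\nu$ by unitary bundle maps, so the
structure on $T$ is invariant.

For the second statement we run the induction on $[0,1]\x X$, with
$\Lambda_d=(\{0,1\}\x X)\cup([0,1]\x X_{<d})$. We start from the two given structures, taken constant in $t$
near $t=0$ and $t=1$. The cut-off functions are chosen on the product, and the exponential map, the homotopy
operator and the flow are taken for each fixed $t$. They all depend smoothly on $t$.
\end{proof}

From now on we fix a normal structure on $X$, and standard charts are taken from it.

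\section{Resolution of the orbifold}\label{sec:resolution}

Let $v\in N$ have stabilizer $H$. The natural map
\begin{equation}\label{eqn:etale}
N^H\x(N_H/H)=N/H\longrightarrow N/\G
\end{equation}
is \'etale at $[v]$, so it is a biholomorphism between small neighbourhoods of $[v]$. We call the image in $N/\G$ of the
points with trivial stabilizer the \emph{free locus}.

\begin{definition}\label{def:system}
Let $\cC$ be a class of models closed under isomorphisms and slices. A \emph{resolution system} on $\cC$ assigns to
each $(N,\G)\in\cC$ a smooth variety $R=R(N,\G)$ and a projective birational morphism $\beta:R\to N/\G$, which is an
isomorphism over the free locus, so that:
\begin{enumerate}
\item Isomorphisms of models lift to the resolutions, and the action of $Z$ lifts to a holomorphic action on $R$.
\item Over small neighbourhoods of $[v]$, the map \eqref{eqn:etale} lifts to a biholomorphism between
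$N^H\x R(N_H,H)$ and $R(N,\G)$.
\end{enumerate}
A \emph{polarization} is a choice of divisors $D=D(N,\G)$ on $R(N,\G)$, not meeting the preimage of the free locus,
such that $-D$ is $\beta$-ample, the lifts in (1) preserve the divisors, and the lifts in (2) take
$N^H\x D(N_H,H)$ to $D(N,\G)$.
\end{definition}

All these lifts are unique, because the preimage of the free locus is dense. We use resolution of singularities in
the following form.

\begin{theorem}[{\cite[Theorem 3.36]{K}}]\label{thm:kollar}
One can assign to every reduced scheme $Y$ of finite type over $\CC$ a finite sequence of blow-ups, with centres
lying over the singular locus of $Y$, whose last term $R(Y)$ is smooth. For a smooth morphism $Y'\to Y$, the
sequence of $Y'$ is the pull-back of the sequence of $Y$, with the blow-ups of empty centre deleted.
\end{theorem}

\begin{proposition}\label{prop:system}
The varieties $R(N/\G)$ form a resolution system on the class of all models. It has a polarization on every class
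$\cC$ with finitely many isomorphism types.
\end{proposition}

\begin{proof}
Projections with smooth fiber and \'etale maps are smooth morphisms. This gives (2) and the lifts of
isomorphisms. The automorphism $(z,y)\mapsto(z,zy)$ of $Z\x N/\G$ lifts to $R(Z\x N/\G)=Z\x R(N/\G)$, which
gives the action.

For the polarization, let $Y$ be the disjoint union of the varieties $\CC^{m-\dim N}\x N/\G$, one for each isomorphism
type in $\cC$, with $m$ fixed and large. Let $E_j$ be the pull-back to $R(Y)$ of the exceptional divisor of the
$j$-th blow-up of $Y$. For suitable positive integers $a_j$, the divisor $-\sum a_jE_j$ is ample relative to $Y$.
On each component, $\sum a_jE_j$ is the product of $\CC^{m-\dim N}$ and a divisor $D(N,\G)$.

Let $p,q:T\to Y$ be \'etale. The maps $(p,\Id)$ and $(q,\Id)$ from $T\sqcup Y$ to $Y$ are \'etale and surjective, so
no blow-up is deleted when we pull back by them. Hence $p^*E_j=q^*E_j$ on $R(T)$ for every $j$. We apply this to the
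automorphisms of $Y$ given by automorphisms of models and by elements of $Z$, and to the maps \eqref{eqn:etale}.
This gives the required compatibilities.
\end{proof}

\begin{proposition}\label{prop:smooth}
A normal structure on $X$ and a resolution system for its models determine an almost complex manifold
$(\tilde X,\tilde J)$ and a proper surjective map $b:\tilde X\to X$. Over a standard chart, $b$ is
$$
\Id\x\beta:B\x R_r\to B\x N_r/\G,\qquad R_r=\beta^{-1}(N_r/\G),
$$
and $\tilde J=J_A$. If the normal structure is $G$-invariant, the action lifts to a smooth action on
$(\tilde X,\tilde J)$. A smooth family of normal structures gives a submersion onto $[0,1]$ with fibers $\tilde X_t$,
on which $\tilde J_t$ depends smoothly on $t$.
\end{proposition}

\begin{proof}
Take two standard charts and a point of their overlap. By Definition \ref{def:system}(2), we may recentre both at
this point without changing the manifolds $B\x R_r$ over a neighbourhood of it. By \eqref{eqn:z} and Definition
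\ref{def:system}(1), the change of charts then lifts to the diffeomorphism $(x,y)\mapsto(f(x),u_0z(x)y)$. The lifts
are unique by density, so they patch over the whole overlap and satisfy the cocycle condition. This defines $\tilde X$
and $b$. The space $\tilde X$ is Hausdorff and second countable, and $b$ is proper, because this holds over each chart.

The structures $J_A$ on the sets $B\x R_r$ correspond to $J$ on the dense set $b^{-1}(X-\Sg)$, so they patch. Finally,
the formula for the lifts is smooth in any parameter on which $f$ and $z$ depend smoothly. This gives the last two
statements.
\end{proof}

We put $E=b^{-1}(\Sg)$ and identify $\tilde X-E$ with $X-\Sg$. Locally $E$ is the product of $B$ and a proper analytic
subset of $R$. Hence it is nowhere dense and does not disconnect any connected open set.

\section{Smoothing the symplectic form preserving positivity}\label{sec:smoothing}

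The form $\om$ need not extend to $\tilde X$, because the potential $|v|^2$ in \eqref{eqn:omA} need not be smooth on
$R$. We are going to replace it by a smooth function of $x$ and $\iota(v)$. For a standard chart, let
$$
\Phi:B\x N_r\to B\x W,\qquad \Phi(x,v)=(x,\iota(v)),\qquad Q(\zeta)=|d\Phi(\zeta)|^2 .
$$
The map $\Phi$ is pseudoholomorphic for the structures $J_A$.

\begin{definition}
A function on an open subset of $X$ is \emph{coarse} if in standard charts it is locally of the form $h\circ\Phi$,
with $h$ smooth. A function $\psi$ is \emph{admissible} if $\psi+|v|^2$ is coarse in standard charts. An orbifold
$2$-form $\sigma$ is \emph{$Q$-positive} if near each point $\sigma[\zeta]\ge c\,Q(\zeta)$ for some $c>0$.
\end{definition}

At a given point, each condition can be checked in a single chart. Indeed, under \eqref{eqn:change} the map $\iota$
changes by a linear map depending smoothly on $x$. Under recentring, since \eqref{eqn:etale} is a local
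biholomorphism, the two embeddings are locally holomorphic functions of each other. So the maps $\Phi$ of two charts are
locally smooth functions of each other, and their forms $Q$ are locally comparable. Finally, $|v|^2$ is preserved by
\eqref{eqn:change}, and under recentring it changes by $|v'|^2$, which is a function on the new base.

We shall use the following properties.
\begin{itemize}
\item Coarse functions are orbifold functions, and their pull-backs to $\tilde X$ are smooth. A smooth function of
finitely many coarse functions is coarse. As $\iota$ embeds $N/\G$, there are coarse bump functions and coarse
partitions of unity.
\item On $X-\Sg$ every smooth function is coarse and admissible, since there are charts with $N=0$.
\item The form $\om$ is $Q$-positive, because it tames $J$ and $\Phi$ is smooth.
\item If $f=h\circ\Phi$ then $dd^cf=\Phi^*dd^ch$. So for coarse $f$ we have, on compact subsets of a chart,
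\begin{equation}\label{eqn:bound}
\big|dd^cf[\zeta]\big|\le C\,Q(\zeta).
\end{equation}
\item If $\psi$ is admissible, then
\begin{equation}\label{eqn:extends}
\om+dd^c\psi=\om_B+dd^c(\psi+|v|^2)
\end{equation}
extends from $X-\Sg$ to a smooth closed form on $\tilde X$.
\end{itemize}

We need an admissible $\psi$ for which \eqref{eqn:extends} is $Q$-positive. We start with a single fiber.

\begin{lemma}\label{lem:fiber}
Let $(N,\G)$ be a model. There are $c>0$ and $Z_u$-invariant functions $f_k$ on $N_1$, each a smooth function of
$\iota$, such that $f_k\to|v|^2$ uniformly and $f_k-c|\iota|^2$ is plurisubharmonic.
\end{lemma}

\begin{proof}
Choose $c>0$ so that $q=|v|^2-c|\iota|^2$ is convex on $N_2$. This function is invariant under $\G$ and $Z_u$. Let
$\delta>0$. Taking the tangent planes of $q$ at the points of a sufficiently fine $\G$-invariant finite net, we find
complex affine functions $\ell_1,\dots,\ell_s$, permuted by $\G$, such that $|q-\max_j\re\ell_j|<\delta$ on
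$\overline{N_1}$.

By Newton's identities, the first $s$ power sums have no common zero in $\CC^s-\{0\}$. By homogeneity there is $C\geq 1$ with
$$
C^{-1}\max_j|z_j|^{2\,s!}\le\sum_{a=1}^s\Big|\sum_{j=1}^s z_j^a\Big|^{2\,s!/a}\le C\max_j|z_j|^{2\,s!}.
$$
We take $z_j=e^{m\ell_j}$, and define
$$
P_a=\Big(\sum_je^{am\ell_j}\Big)^{s!/a},\qquad q'=\frac1{2m\,s!}\log\sum_a|P_a|^2 .
$$
The $P_a$ are $\G$-invariant entire functions without common zeros, and $|q'-q|<2\delta$ on $\overline{N_1}$ for
large $m$. Now replace each $P_a$ by a Taylor polynomial at $0$ of high degree. There is still no common zero on
$\overline{N_1}$, and the estimate persists. These polynomials are invariant, hence they are polynomials in $\iota$.
So $q'$ is plurisubharmonic, and $q'=h\circ\iota$ with $h$ smooth near the $Z_u$-invariant compact set
$\iota(\overline{N_1})$.

The average $\bar q$ of $q'$ over $Z_u$ has the same properties, and $|\bar q-q|<2\delta$. We take
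$f_k=\bar q+c|\iota|^2$ with $\delta=1/k$.
\end{proof}

Next we pass from the fiber to a chart. We have no upper bound on the second derivatives of $f_k$. By Lemma
\ref{lem:coupling}, however, only certain first derivatives enter in the horizontal directions, and convexity
controls them.

\begin{lemma}\label{lem:local}
Every point of $\Sg$ lies in arbitrarily small standard charts $V$ with the following property. There are $c'>0$ and
admissible functions $\psi_k$ on $V$, converging uniformly to $0$, such that for all $k$
$$
(\om+dd^c\psi_k)[\zeta]\ge c'\,Q(\zeta)\quad\text{on }V .
$$
\end{lemma}

\begin{proof}
Take a chart $B\x N_r$ centred at the point. Shrinking $B$, we may assume that $A$ is bounded and that
$\om_B[\xi]\ge2c_0|\xi|^2$ and $\|F_A[\xi]\|\le C|\xi|^2$, for positive constants $c_0$ and $C$. Here $\|\cdot\|$ is
the operator norm. Shrinking $r$, we may assume that $r\le\frac13$ and $5r^2C\le c_0$.

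Put $\psi_k=f_k-|v|^2$, with $f_k$ as in Lemma \ref{lem:fiber}. Discarding finitely many $k$, we have
$|f_k|\le9r^2$ on the ball of radius $er$. Let $|v|<r$, and let $a\in\fz$ with $\|a\|\le1$. The function
$z\mapsto f_k(e^{za}v)$ is defined and subharmonic for $|\im z|\le1$, and does not depend on $\re z$. So
$t\mapsto f_k(e^{\ii ta}v)$ is convex on $[-1,1]$. It is bounded by $9r^2$ in absolute value, hence its derivative at $0$ is bounded by
$18r^2$. That derivative is $-4\,d^c_Nf_k(av)$. Therefore
$$
|d^c_Nf_k(av)|\le5r^2\|a\|\qquad\text{for all }a\in\fz,\ |v|<r .
$$
By \eqref{eqn:extends} and Lemma \ref{lem:coupling}, for $\zeta=(\xi,w)$,
\begin{align*}
(\om+dd^c\psi_k)[\zeta]&=\om_B[\xi]+dd^c_Nf_k[\zeta^{\mathrm v}]+d_N^cf_k(F_A[\xi]v)\\
&\ge c_0|\xi|^2+c\,|d\iota(\zeta^{\mathrm v})|^2 .
\end{align*}
The difference $d\iota(\zeta^{\mathrm v})-d\iota(w)$ is bounded by a constant times $|\xi|$. So the right hand side
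dominates a fixed positive multiple of $Q(\zeta)=|\xi|^2+|d\iota(w)|^2$.
\end{proof}

To patch these functions we recall the regularized maximum \cite[Lemma I.5.18]{D}. Given $s>0$, take a smooth even
probability density $\theta$ supported in $[-s/4,s/4]$, and put
$$
M(t_0,\dots,t_m)=\int_{\RR^{m+1}}\max_i(t_i+h_i)\prod_i\theta(h_i)\,dh .
$$
This function is smooth, convex, symmetric and non-decreasing in each variable, and $M(t_0)=t_0$. Adding a constant
to all the variables adds it to $M$. A variable can be omitted if it is smaller than another one by at least $s/2$.

For orbifold functions $\psi_i$ and $\psi=M(\psi_0,\dots,\psi_m)$, the chain rule gives
$$
dd^c\psi[\zeta]=\sum_i\bd_iM\,dd^c\psi_i[\zeta]
+\tfrac14\sum_{i,j}\bd_i\bd_jM\,\big(d\psi_i(\zeta)d\psi_j(\zeta)+d\psi_i(J\zeta)d\psi_j(J\zeta)\big).
$$
The last sum is non-negative, $\bd_iM\ge0$ and $\sum\bd_iM=1$. Hence
\begin{equation}\label{eqn:max}
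(\om+dd^c\psi)[\zeta]\ge\min_i\,(\om+dd^c\psi_i)[\zeta].
\end{equation}

\begin{proposition}\label{prop:smoothing}
Let $\Sg$ be compact. There is an admissible function $\psi$ on $X$, with compact support in $U$, such that
$\om+dd^c\psi$ is $Q$-positive.
\end{proposition}

\begin{proof}
Cover $\Sg$ by charts $V_1,\dots,V_m\subset U$ as in Lemma \ref{lem:local}, with functions $\psi_{i,k}$. Choose
coarse functions $\chi_i$ on $V_i$, equal to $-1$ outside a compact set $C_i\subset V_i$, such that the sets
$\{\chi_i=1\}$ cover $\Sg$. The constant in Lemma \ref{lem:local} does not depend on $k$. So by \eqref{eqn:bound} there is
$s>0$ such that $\om+dd^c(\psi_{i,k}+s\chi_i)$ is $Q$-positive on $V_i$ for all $i$ and $k$. With $s$ fixed, choose $k$
so that $|\psi_{i,k}|<s/4$ for all $i$. Put
$$
\psi_0=0\ \text{ on }X,\qquad\psi_i=\psi_{i,k}+s\chi_i\ \text{ on }V_i ,
$$
and let $\psi(p)$ be the regularized maximum of those $\psi_i(p)$ which are defined.

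On $V_i-C_i$ we have $\psi_i<\psi_0-3s/4$, so $\psi_i$ can be omitted. Hence near any point $p$, the function $\psi$ is
the regularized maximum of a fixed collection, namely the $\psi_i$ defined at $p$. Thus $\psi$ is an orbifold
function, it vanishes outside $\bigcup C_i$, and $\om+dd^c\psi$ is $Q$-positive by \eqref{eqn:max}.

It remains to check admissibility at a point $p\in\Sg$. Some $\psi_i$ is larger than $3s/4$ near $p$, so $\psi_0$ can be
omitted there. Then $\psi+|v|^2$ is the regularized maximum of the coarse functions $\psi_i+|v|^2$ with $p\in V_i$,
and so it is coarse.
\end{proof}

\section{Symplectic form on the resolution}\label{sec:form}

In this section $\Sg$ is compact and the resolution system is polarized. Over a standard chart, consider the
pseudoholomorphic map
$$
\tilde\Phi=\Id\x(\iota\circ\beta):B\x R_r\to B\x W .
$$
Let $\cK\subset T\tilde X$ be the set of vectors killed by $d\tilde\Phi$. It does not depend on the chart, since it
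consists of the vectors killed by the differentials of all coarse functions. It is $\tilde J$-invariant, its vectors
are tangent to the fibers $\{x\}\x R_r$, and it is zero outside $E$.

Let $\om'$ be the smooth extension to $\tilde X$ of the form of Proposition \ref{prop:smoothing}. By continuity we have locally
$\om'[\zeta]\ge c\,|d\tilde\Phi(\zeta)|^2$. So
\begin{equation}\label{eqn:semipos}
\om'[\zeta]\ge0\ \text{ for all }\zeta,\qquad\om'[\zeta]>0\ \text{ for }\zeta\notin\cK .
\end{equation}
The polarization supplies the missing positivity.

\begin{proposition}\label{prop:eta}
There is a smooth function $\tau$ on $X-\Sg$, vanishing outside a compact subset of $U$, such that $dd^c\tau$ extends to
a smooth form $\eta$ on $\tilde X$ with $\eta[\zeta]>0$ for all non-zero $\zeta\in\cK$.
\end{proposition}

\begin{proof}
We work first over a standard chart. Let $g$ be a local equation of the divisor $D$ on $R$. Since $Z$ acts
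holomorphically and preserves $D$, the quotient $g'(zy)/g(y)$ is holomorphic and nowhere zero in $(z,y)$, for any two
local equations $g$ and $g'$.

Call a function $\tau$, defined away from $E$, \emph{logarithmic} if
$\tau-\log|g|^2$ extends smoothly across $E$ for every local equation $g$. By the previous remark and Definition
\ref{def:system}, this does not depend on the chart.

We claim that $dd^c\log|g|^2$ extends to a smooth form whose restriction to each $\{x\}\x R$ is zero. Let
$\lambda=dg/g$, and define a $1$-form $\kappa$ by $\kappa(\xi,w)=\lambda(A(\xi)_R)$. It vanishes on the fibers. It is
smooth, because $\lambda(a_R)$ is the derivative of $g(e^{ta}y)/g(y)$ at $t=0$. The form
$(\lambda+\kappa)(\zeta)=\lambda(\zeta^{\mathrm v})$ is complex linear, so
$\lambda\circ\tilde J=\ii\lambda+\ii\kappa-\kappa\circ\tilde J$. Therefore
$$
d^c\log|g|^2=-\tfrac12\re(\lambda\circ\tilde J)=\tfrac12\im\lambda+\tfrac12\re(\kappa\circ\tilde J-\ii\kappa).
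$$
The first term is closed, and the second is smooth and vanishes on the fibers. This proves the claim. In particular
$dd^c\tau$ extends smoothly for every logarithmic $\tau$.

Since $N/\G$ is affine and $-D$ is $\beta$-ample, there are $m>0$ and sections $s_0,\dots,s_l$ of $\mathcal O(-mD)$,
without common zeros, such that
$$
(\iota\circ\beta,[s_0:\dots:s_l]):R\to W\x\CP^l
$$
is an embedding. We regard the $s_j$ as rational functions, so that the $s_j/g^m$ are holomorphic without common zeros.
Then
$$
\frac1m\log\sum_j|s_j|^2=\log|g|^2+\frac1m\log\sum_j|s_j/g^m|^2
$$
is logarithmic. By the claim, its $dd^c$ restricts on each fiber to a positive multiple of the pull-back of the
Fubini--Study form. So it is positive on the non-zero vectors of $\cK$.

Now cover $\Sg$ by finitely many standard charts $V_i\subset U$, and let $\tau_i$ be the functions just constructed.
Take coarse functions $\rho_i\ge0$, with compact support in $V_i$, whose sum is $1$ near $\Sg$. Put
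$\tau=\sum\rho_i\tau_i$. Near a point of $\Sg\cap V_j$ we have
$$
\tau=\tau_j+\sum_i\rho_i(\tau_i-\tau_j),
$$
and the differences $\tau_i-\tau_j$ are smooth on $\tilde X$. So $dd^c\tau$ has a smooth extension $\eta$. If $\zeta\in\cK$,
then $d\rho_i(\zeta)$, $d\rho_i(\tilde J\zeta)$ and $dd^c\rho_i[\zeta]$ vanish, because $\rho_i$ factors locally through
$\tilde\Phi$. Hence $\eta[\zeta]=\sum\rho_i\,dd^c\tau_i[\zeta]$, which is positive for $\zeta\ne0$.
\end{proof}

\begin{theorem}\label{thm:form}
Let $\Sg$ be compact. For every normal structure and every polarized resolution system, the form
$$
\tilde\om=\om'+\e\eta
$$
is symplectic and tames $\tilde J$ if $\e>0$ is small enough. It equals $b^*\om$ outside a compact subset of $b^{-1}(U)$.
\end{theorem}

\begin{proof}
The form is closed, and the last statement holds by construction. Outside the support of $\eta$ we have $\cK=0$, so
$\tilde\om=\om'$ tames $\tilde J$ there by \eqref{eqn:semipos}. Fix a metric on $\tilde X$ and consider the unit vectors over
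the support of $\eta$. Those with $\eta[\zeta]\le0$ form a compact set disjoint from $\cK$. On it $\om'[\zeta]$ has a
positive lower bound, so $\tilde\om[\zeta]>0$ for small $\e$. For the others $\tilde\om[\zeta]\ge\e\eta[\zeta]>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
The existence and part (1) follow from Propositions \ref{prop:normal} and \ref{prop:smooth} and Theorem \ref{thm:form}.

For (2), take an invariant normal structure and shrink $U$ to an invariant neighbourhood of $\Sg$. The action lifts to
$(\tilde X,\tilde J)$. We replace $\tilde\om$ by its average, which is closed, tames $\tilde J$ and equals $b^*\om$ outside
$b^{-1}(U)$. On $X-\Sg$ it is $\om+d\gamma$, where $\gamma$ is the average of $d^c(\psi+\e\tau)$.

Let $\mu$ be a moment map, so that $d\mu^a=\om(a_X,\cdot)$ for $a$ in the Lie algebra of $G$. Then
$\tilde\mu^a=\mu^a-\gamma(a_X)$ is a moment map for $\tilde\om$ on $\tilde X-E$, equal to $\mu$ outside $b^{-1}(U)$. On a
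small ball $V\subset\tilde X$, the closed form $\tilde\om(a_{\tilde X},\cdot)$ has a smooth primitive. This differs from
$\tilde\mu^a$ by a constant on the connected set $V-E$. So $\tilde\mu$ extends smoothly to $\tilde X$.

For (3), take two normal structures and symplectic forms $\tilde\om_0$, $\tilde\om_1$ taming the corresponding almost
complex structures. Join the normal structures by a smooth family. The submersion of Proposition \ref{prop:smooth} is
proper, hence trivial. So we get a path $\tilde J_t$ on a fixed compact manifold. By Theorem \ref{thm:form} each
$\tilde J_t$ is tamed by a symplectic form, and this form also tames $\tilde J_{t'}$ for $t'$ near $t$. The closed forms
taming a given structure form a convex set. So a partition of unity on $[0,1]$ gives a path of symplectic forms from
$\tilde\om_0$ to $\tilde\om_1$.
\end{proof}

\begin{remark}
Compactness cannot be dropped from Theorem \ref{thm:form}. Take $X=\CC\x\CC^2/\{\pm1\}$ with its obvious normal
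structure and the minimal resolution $R$. Let $U=\{|v|<r(x)\}$, where $r(x)\to0$ at infinity. Suppose that a closed form
tames $\tilde J$ and equals $b^*\om$ outside $b^{-1}(U)$. The area $a>0$ of the $(-2)$-sphere in $\{x\}\x R$ does not depend on
$x$. The symplectic volume of $\{x\}\x R_{r(x)}$ is then $(\pi^2r(x)^4-a^2)/4$, which is negative for large $|x|$. This is
impossible.
\end{remark}

\section{Non-compact isotropy}\label{sec:noncompact}

Around a non-compact component of $\Sg$ we keep the manifold $\tilde X$, but no longer ask the form to tame $\tilde J$. We
need a relative version of Gromov's existence theorem for symplectic forms on open manifolds \cite{G}. As the boundary
may be non-compact, we include the argument, following \cite{EM}.

\begin{lemma}\label{lem:gromov}
Let $Y$ be a connected non-compact manifold with boundary, of dimension $2n\ge4$. Let $\sigma$ be a non-degenerate
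$2$-form and $\alpha$ a closed $2$-form on $Y$, with $\sigma=\alpha$ near $\bd Y$. Then $Y$ has a symplectic form equal to
$\alpha$ near $\bd Y$.
\end{lemma}

\begin{proof}
We use the relative holonomic approximation theorem \cite[Theorem 3.1.1 and the remarks following it]{EM}. It concerns
a section of a jet bundle near a polyhedron $P$ of positive codimension, which is holonomic near a subpolyhedron $P_0$. It
provides a diffeomorphism $h$, equal to the identity near $P_0$, and a holonomic section near $h(P)$, which is equal to the
given one near $P_0$ and is as close to it as we wish in the fine $C^0$ topology.

Let $P$ be the $(2n-1)$-skeleton of a smooth triangulation of $Y$, and $P_0=\bd Y$. The exterior derivative defines a
surjective bundle map $J^1(T^*Y)\to\Lambda^2T^*Y$. Lift $\sigma-\alpha$ to a section of $J^1(T^*Y)$ which vanishes near
$\bd Y$. The theorem gives $h$ and a $1$-form $\gamma$ near $h(P)$, zero near $\bd Y$, such that $\alpha+d\gamma$ is
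non-degenerate. So $h^*(\alpha+d\gamma)$ is symplectic on an open set $O\supset P$ and equals $\alpha$ near $\bd Y$. It now
suffices to find an embedding $Y\to O$ which is the identity near $\bd Y$.

Let $\Theta$ be the set of barycentres of the $2n$-simplices. Pushing radially in each simplex embeds $Y-\Theta$ in $O$,
by a map which is the identity near $P$. To embed $Y$ in $Y-\Theta$, exhaust $Y$ by compact sets
$\emptyset=C_0\subset C_1\subset\cdots$ such that no component of $Y-C_j$ is relatively compact. Join each point of
$\Theta\cap(C_{j+1}-C_j)$ to infinity by a proper ray in $Y-(C_j\cup\bd Y)$. The rays form a locally finite family. As
$2n\geq4$, we can take them embedded and disjoint.

Thicken the rays to a locally finite family of disjoint closed tubes in the interior of $Y$. Each tube has coordinates
$(y,t)\in D^{2n-1}\x[-2,\infty)$, in which the ray is $\{0\}\x[0,\infty)$. Let $\varphi:[-2,\infty)\to[-2,0)$ be a
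diffeomorphism with $\varphi(t)=t$ for $t\le-1$. Let $\chi:D^{2n-1}\to[0,1]$ be smooth, zero near the boundary, with
$\chi(0)=1$. The maps
$$
(y,t)\mapsto\big(y,(1-\chi(y))t+\chi(y)\varphi(t)\big)
$$
extend by the identity to an embedding of $Y$ which misses all the rays.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Propositions \ref{prop:normal}, \ref{prop:system} and \ref{prop:smooth} give $b:(\tilde X,\tilde J)\to X$ satisfying (1).
The set $\Sg$ is closed and locally connected, so its components $\Sg_i$ have disjoint open neighbourhoods $U_i\subset U$
forming a locally finite family. It suffices to find on each $b^{-1}(U_i)$ a symplectic form which equals $b^*\om$ outside
a subset that is closed in $\tilde X$.

If $\Sg_i$ is compact, only finitely many models occur in $U_i$. So Proposition \ref{prop:system} gives a polarization, and
we apply Theorem \ref{thm:form} to $U_i$.

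Suppose that $\Sg_i$ is not compact. Then $n\ge2$, since $\Sg$ is discrete when $n=1$. The fibers of $b$ are connected by
Zariski's main theorem, so $b^{-1}(\Sg_i)$ is closed, connected and non-compact. Choose a connected submanifold with
boundary $Y\subset b^{-1}(U_i)$, of codimension zero and closed in $\tilde X$, which contains $b^{-1}(\Sg_i)$ in its
interior. Patching $b^*\om$ near $\bd Y$ with any $2$-form taming $\tilde J$, we get a non-degenerate form $\sigma$ on $Y$.

Cover $\Sg_i$ by standard charts $V_j$, with fiber coordinates $v_j$, whose preimages lie in the interior of $Y$. Take a
coarse partition of unity on $X$ subordinate to these charts and $X-\Sg_i$, and let $\rho_j$ correspond to $V_j$. The
function $\psi=-\sum\rho_j|v_j|^2$ is admissible on $U_i$, since in any standard chart we have
$\psi+|v|^2=\sum\rho_j(|v|^2-|v_j|^2)$ near $\Sg_i$. By \eqref{eqn:extends}, $\om+dd^c\psi$ extends to a smooth closed form
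$\alpha$ on $Y$, and $\alpha=b^*\om=\sigma$ near $\bd Y$. Lemma \ref{lem:gromov} gives a symplectic form on $Y$, which we
extend by $b^*\om$.
\end{proof}

\section{Examples}\label{sec:examples}

We finish with three families of orbifolds whose strata intersect in general.

\smallskip\noindent\textbf{Example 1. Crepant resolutions.}
We prove Corollary \ref{cor:CY}. The models of $X$ satisfy $\dim N\le3$ and $\G<\SU(N)$. Let $R(N,\G)$ be the
$\G$-Hilbert scheme of $N$. It parametrizes the \emph{clusters}, that is, the invariant finite subschemes of $N$ whose
coordinate ring is the regular representation. By the theorem of Bridgeland, King and Reid \cite[Theorem 1.2]{BKR}, it is
smooth and irreducible, and the projective morphism $\beta:R\to N/\G$ is a crepant resolution. Over the free locus $\beta$
is an isomorphism.

Condition (1) of Definition \ref{def:system} follows from the universal property. For (2), a $\G$-cluster supported near
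the orbit of $v$ is the disjoint union of $[\G:H]$ translates of an $H$-cluster supported near $v$. The coordinates of $N^H$
are $H$-invariant, so they are constant on every $H$-cluster. Both facts hold in families, and they identify $R(N,\G)$ with
$N^H\x R(N_H,H)$ over a neighbourhood of $[v]$.

To polarize the system, let $\cT$ be the bundle over $R$ whose fibers are the coordinate rings of the clusters. It is a
quotient of the trivial bundle of polynomials of degree at most $|\G|$, and this quotient determines the cluster. So $R$ has
an injective proper morphism to the product of $N/\G$ and a Grassmannian, and $\det\cT$ is $\beta$-ample. The discriminant
of the trace form is a section of $(\det\cT)^{-2}$ which does not vanish over the free locus. Its divisor $\Delta_\G$ is
preserved by linear symmetries, and $-\Delta_\G$ is $\beta$-ample. Under the identification above
$\Delta_\G=[\G:H]\,\Delta_H$. Hence
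$$
D(N,\G)=\frac m{|\G|}\,\Delta_\G
$$
is a polarization, where $m$ is a common multiple of the orders of the isotropy groups of $X$.

Theorem \ref{thm:compact} now gives $(\tilde X,\tilde\om)$, with $\tilde\om$ taming $\tilde J$. The isotropy groups act
trivially on the canonical bundle $K_X$ of $J$, so $K_X$ is an ordinary line bundle on the topological space $X$. Over a
standard chart, the splitting $\zeta\mapsto(\xi,\zeta^{\mathrm v})$ gives $K_X=K_B\otimes K_N$ and
$K_{\tilde X}=K_B\otimes K_R$. As $\beta$ is crepant, the constant holomorphic volume form of $N$ induces a nowhere vanishing
holomorphic form on $R$. Thus the identification of $b^*K_X$ with $K_{\tilde X}$ over $X-\Sg$ extends to an isomorphism over
$\tilde X$.

Finally, if the canonical orbifold bundle has a nowhere vanishing section, then the isotropy groups have determinant $1$.
So the above applies and $K_{\tilde X}$ is trivial. This completes the proof of Corollary \ref{cor:CY}.

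\smallskip\noindent\textbf{Example 2. Symplectic reductions.}
Let a compact Lie group $G$ act on a symplectic manifold with proper moment map $\mu$, and let $0$ be a regular value. Then
$\mu^{-1}(0)/G$, with its effective orbifold structure, is a compact symplectic orbifold. Theorem \ref{thm:compact} resolves
it, whether or not $G$ and the stabilizers are abelian. A Hamiltonian action of a second compact group, commuting with $G$
and preserving $\mu$, induces a Hamiltonian action on the resolution. This extends the resolution of torus quotients in
\cite{NP1,NP2} to all compact groups.

\smallskip\noindent\textbf{Example 3. Finite quotients and symmetric products.}
Let a finite group $\G$ act effectively on a closed symplectic manifold $M$. The system of Proposition \ref{prop:system}
associates to the action a closed symplectic manifold resolving $M/\G$, well defined up to diffeomorphism and deformation.
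In particular the symmetric products $M^k/S_k$ have symplectic resolutions, for every $k$ and in every dimension. For
$\dim M=4$, a resolution modelled on the Hilbert scheme of points was obtained by Voisin \cite{Vo}.

\end{document}
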